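\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mass}[1]{\mathbf{M}(#1)}
\newcommand{\fillvol}{\operatorname{Fillvol}}
\newcommand{\asrk}{\operatorname{asrk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hadamard manifolds of infinite asymptotic dimension]{Asymptotic rank and asymptotic dimension of Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a four-dimensional Hadamard manifold of asymptotic rank two which has infinite asymptotic dimension and admits no linear isoperimetric inequality for $2$-cycles. Four is the smallest dimension in which either phenomenon can occur. We also construct a five-dimensional Hadamard manifold which does not coarsely embed into Hilbert space.
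\end{abstract}

\maketitle

\section{Introduction}

A Hadamard manifold is a complete, simply connected, smooth Riemannian manifold of non-positive sectional curvature. This article is concerned with two ways of measuring the dimension of such a manifold $M$ at large scales. The asymptotic rank $\asrk(M)$, introduced by Wenger \cite{We}, is the largest dimension of a normed ball which arises as a Gromov--Hausdorff limit of subsets of $M$, scaled down by factors tending to infinity. It never exceeds $\dim M$. Gromov's asymptotic dimension \cite[\S1.E]{Gr} is defined by means of uniformly bounded coverings. Whether it is finite for every Hadamard manifold is a question going back to Gromov. The answer is positive for homogeneous manifolds and for manifolds of pinched negative curvature \cite{LS}, and in dimension at most three \cite{JL}, see also \cite{PS}. In these cases even the Nagata dimension is finite, which means that the size of the coverings is linearly controlled.

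The two notions meet in the study of filling problems. By the main theorem of \cite{We}, $k$-cycles with $k\geq\asrk(M)$ satisfy a sub-Euclidean isoperimetric inequality. Gromov's isoperimetric gap conjecture \cite[\S6.B$_2$]{Gr}, originally stated for cocompact spaces, predicts a linear inequality
\begin{equation}\label{eq:linear}
 \fillvol(T)\leq C\,\mass{T}
\end{equation}
in this range. Following work in rank two \cite{DLPS,LSU}, Peteranderl \cite{Pe} proved \eqref{eq:linear} for all ${\rm CAT}(0)$-spaces of finite asymptotic Nagata dimension. Stadler \cite{St} then showed, using cones over hyperbolic surfaces, that \eqref{eq:linear} fails for some singular ${\rm CAT}(0)$-spaces. This left open the possibility that every Hadamard manifold has finite Nagata dimension and therefore satisfies \eqref{eq:linear}. Our main result shows that both statements are false.

\begin{thm}\label{thm:main}
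There exists a four-dimensional Hadamard manifold $M$ of negative curvature with the following properties:
\begin{enumerate}
\item $\asrk(M)=2$;
\item $M$ has infinite asymptotic dimension;
\item there are integral $2$-cycles $T_n$ in $M$ with $\fillvol(T_n)/\mass{T_n}\to\infty$.
\end{enumerate}
\end{thm}

By \cite{JL} and \cite{Pe} the dimension four is optimal. Taking products we obtain examples of every higher rank.

\begin{cor}\label{cor:products}
For every $k\geq 2$ there is a Hadamard manifold of dimension $k+2$ and asymptotic rank $k$ in which \eqref{eq:linear} fails for $k$-cycles.
\end{cor}

A space of finite asymptotic dimension coarsely embeds into Hilbert space, and the latter property suffices for many applications, see \cite{Yu}. One may therefore ask whether at least this weaker property holds for all Hadamard manifolds. For singular ${\rm CAT}(0)$-spaces it fails, because cones over graphs of large girth can contain expanders \cite{Ko}. Hadamard manifolds do not contain coarsely embedded expanders, see \cite{IN}. Nevertheless, we have:

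\begin{thm}\label{thm:hilbert}
There exists a five-dimensional Hadamard manifold which admits no coarse embedding into a Hilbert space.
\end{thm}

If $M$ is a Hadamard manifold then the metric $dt^2+e^{2t}g_M$ on $\R\times M$ has curvature at most $-1$, and it induces the distance $2\operatorname{arsinh}(d_M/2)$ on $\{0\}\times M$. Consequently:

\begin{cor}
There are Hadamard manifolds of curvature at most $-1$ which have dimension five and infinite asymptotic dimension, and others which have dimension six and do not coarsely embed into Hilbert space.
\end{cor}

The manifolds above are not cocompact, and we have no lower bound on their curvature. In particular, they say nothing about the cocompact case of the gap conjecture. Our last theorem shows that the covering hypothesis in \cite{LSU,Pe} can fail even under two-sided curvature bounds.

\begin{thm}\label{thm:bounded}
There exists a four-dimensional Hadamard manifold with curvature in $[-1,0)$ whose asymptotic Nagata dimension is infinite.
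\end{thm}

The following question remains open.

\medskip
\noindent{\bf Problem:} Does every four-dimensional Hadamard manifold coarsely embed into Hilbert space?
\medskip

The main ingredient of the proofs is the approximation, by convex subsets of Hadamard $4$-manifolds, of Euclidean cones over certain closed surfaces of large injectivity radius. The idea of using such cones to violate \eqref{eq:linear} is Stadler's. His surfaces, however, are congruence covers and hence expanders, so that his cones cannot be approximated in this way. Ours are obtained from a hexagon by a very large number of doublings along sparse parts of the boundary (Section~\ref{sec:surfaces}). We show that a thin product $S\times I$ can be expanded, keeping an upper curvature bound, until it contains a thin product $S'\times I$, where $S'$ is the double of $S$ (Section~\ref{sec:unfolding}). This process is then carried out along the radial direction of a cone, and the superfluous part is cut away by a convex function (Section~\ref{sec:blocks}). The point is that each step restores the spare direction $I$, so the dimension does not grow with the number of doublings.

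Several auxiliary arguments have well-known sources. Slow variation of metrics along a warped product goes back to Farrell and Jones \cite{FJ}, and logarithmic cut-offs are used as in \cite{BaH}. Extensions across convex boundaries were studied in \cite{PV}. The lower bound for the asymptotic dimension follows Willett's argument for graphs of large girth \cite{Wi}. The obstruction in Theorem~\ref{thm:hilbert} is a relative expander in the sense of Arzhantseva and Tessera \cite{AT}.

\section{Preliminaries}

\subsection{Fillings, coverings and embeddings}
We use integral currents as in \cite{AK}. The mass of $T$ is denoted by $\mass{T}$, and $\fillvol(T)$ is the infimal mass of an integral current with boundary $T$. A metric space has asymptotic dimension at most $d$ if for every $\rho>0$ there are $D<\infty$ and a covering by sets of diameter at most $D$ such that every ball of radius $2\rho$ meets at most $d+1$ of them. Its asymptotic Nagata dimension is at most $d$ if one can take $D=c\rho$ for some $c$ and all large $\rho$. A map $f$ is a coarse embedding if
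\[
\rho_-(d(x,y))\leq d(f(x),f(y))\leq\rho_+(d(x,y))
\]
for non-decreasing functions $\rho_\pm$ with $\rho_-(t)\to\infty$ as $t\to\infty$. The definition of $\asrk$ given above is equivalent to the original one, which uses biLipschitz images of compact subsets of $\R^k$ of positive measure \cite[Proposition 3.1]{We}.

\subsection{Curvature and convexity}
Consider a metric $dt^2+g_t$ and let $A=\frac12g_t^{-1}\partial_tg_t$. Every tangent plane is spanned by $v$ and $\cos\alpha\,\partial_t+\sin\alpha\,v'$ for some $g_t$-orthonormal pair $v,v'$. By the equations of Gauss and Codazzi its curvature is
\begin{equation}\label{eq:curv}
 \cos^2\alpha\,K(v,\partial_t)+\sin^2\alpha\,K(v,v')\pm2\sin\alpha\cos\alpha\,\langle(\nabla_vA)v'-(\nabla_{v'}A)v,v\rangle,
\end{equation}
where
\begin{align*}
 K(v,\partial_t)&=-\langle(\partial_tA+A^2)v,v\rangle,\\
 K(v,v')&=K_{g_t}(v,v')-\langle Av,v\rangle\langle Av',v'\rangle+\langle Av,v'\rangle^2.
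\end{align*}

For a warped product $g_B+f^2g_F$ and a function $\varphi$ on the fiber $F$ we have
\begin{equation}\label{eq:hess}
 \Hess(f\varphi)=\varphi\Hess_Bf+f\left(\Hess_F\varphi+|\nabla f|^2\varphi\,g_F\right).
\end{equation}
If $F=\R$ then every sectional curvature is a convex combination of a sectional curvature of $B$ and a number $-\Hess f(v,v)/f$ with $|v|=1$. All of the latter numbers occur as curvatures, so $f$ is convex whenever the warped product is negatively curved. See \cite{BO}.

A lower support of a function $\psi$ at $p$ is a smooth function $\varphi\leq\psi$, defined near $p$, with $\varphi(p)=\psi(p)$. A continuous function which has at each point $p$ a lower support with $\Hess_p\varphi\geq0$ is convex. We call a continuous function $\psi\geq0$ on $(\Lambda,G)$ \emph{admissible} if at every $p$ with $\psi(p)>0$ it has a lower support with $\Hess_p\varphi\geq-\varphi(p)G$. In this case, by \eqref{eq:hess},
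\begin{equation}\label{eq:admissible}
 b(r)\psi\ \text{ is convex for the metric }dr^2+b(r)^2G\text{ whenever }b'\geq1,\ b''\geq0.
\end{equation}

Recall from \cite[II.4]{BH} that a complete, simply connected, locally ${\rm CAT}(0)$ length space is ${\rm CAT}(0)$, and that a closed, connected, locally convex subset of a ${\rm CAT}(0)$-space is convex.

\subsection{Slowly expanding cones}
A smooth family of metrics $G_\sigma$, with $\sigma$ in a compact interval, will be called \emph{uniform} if the curvature tensor and the tensors $\partial_\sigma G$, $\partial_\sigma^2G$, $\nabla\partial_\sigma G$ are bounded with respect to $G_\sigma$.

\begin{lem}\label{lem:slow}
Let $G_\sigma$ be a uniform family with curvature at most $\frac12$ and $\partial_\sigma G\geq cG$ for some $c>0$. Then $dr^2+r^2G_{\eps\log r}$ has negative curvature for all small $\eps>0$.
\end{lem}

\begin{proof}
We have $A=r^{-1}(1+\eps H)$ with $H=\frac12G^{-1}\partial_\sigma G\geq c/2$. Thus
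\[
\partial_rA+A^2=r^{-2}(\eps H+O(\eps^2)),\qquad |\nabla A|=r^{-2}O(\eps).
\]
By \eqref{eq:curv}, the product of $r^2$ with any sectional curvature is at most
\[
 -\tfrac{c}{4}\eps\cos^2\alpha-\tfrac14\sin^2\alpha+C\eps|\sin\alpha\cos\alpha|,
\]
with $C$ independent of $\eps$. This is negative for small $\eps$.
\end{proof}

\section{Surfaces obtained by repeated doubling}\label{sec:surfaces}

Glue six Euclidean squares around a common vertex and smooth the cone point in a rotationally symmetric way. This gives a right-angled hexagon $\Pi$ of non-positive curvature which is flat near its boundary. Label its edges cyclically by $a_1,c_1,a_2,c_2,a_3,c_3$, and let $W$ be the corresponding right-angled Coxeter group. It acts on a Hadamard surface $X$ with fundamental domain $\Pi$. The translates of $\Pi$ are called \emph{tiles}, and the fixed lines of reflections are called \emph{walls}. The walls have flat tubular neighborhoods of a fixed width. They fall into finitely many orbits, and the stabilizer of each wall acts cocompactly on it. Since $X$ is biLipschitz to the hyperbolic plane, it is Gromov hyperbolic, and there is $\lambda_0>0$ with
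\begin{equation}\label{eq:gap}
 \int_X|\nabla\varphi|^2\geq\lambda_0\int_X\varphi^2
\end{equation}
for all compactly supported Lipschitz functions $\varphi$.

A \emph{tiled surface} is a compact connected surface $S$ obtained from copies of $\Pi$ by gluing equally labeled edges via the identity, with four tiles at each interior vertex and one or two tiles at each boundary vertex. Its universal cover develops onto a convex union of tiles in $X$, and $\pi_1S$ becomes a subgroup of $W$. We write $\hat S:=X/\pi_1S$. This is a complete surface which contains $S$ and retracts onto it by the nearest point projection.

A \emph{side} of $S$ is a maximal geodesic in $\partial S$. All edges of a side carry the same label. A non-empty union $F$ of sides is a \emph{$D$-wide mirror} if the walls containing lifts of these sides have mutual distances greater than $2D$. The double $S'$ of $S$ along $F$ is then again a tiled surface, and it retracts onto $S$ by folding. Let $\hat F\subset\hat S$ be the image of the walls just mentioned, and let $\hat S^F\supset S$ be the closed region which it bounds. The double of $\hat S^F$ along $\hat F$ is complete and tiled, and it deformation retracts to $S'$. It is therefore equal to $\hat S'$.

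We need to know that a closed surface can be reached using only wide mirrors. For a set $R$ of involutions in a group and an involution $t$, put
\[
 e_t(R):=(R\setminus\{t\})\cup t(R\setminus\{t\})t.
\]

\begin{lem}\label{lem:two-groups}
In every finite $2$-group $P$ there are involutions $t_1,\dots,t_l$ such that $e_{t_l}\circ\dots\circ e_{t_1}(R)=\emptyset$ for every set $R$ of involutions in $P$.
\end{lem}

\begin{proof}
We argue by induction on $|P|$. A cyclic group contains at most one involution, so we may assume that $P$ is not cyclic. Then $P$ is the union of its maximal subgroups $P_1,\dots,P_q$, all of which are normal. Apply, one after the other, the sequences provided by induction for $P_1,\dots,P_q$. The operations $e_t$ commute with unions, and they replace an element by conjugates of it or by nothing. Hence the $i$-th sequence removes all elements lying in $P_i$, and no such element is created afterwards.
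\end{proof}

\begin{prop}\label{prop:surfaces}
For every sufficiently large $D$ there are tiled surfaces $\Pi=S_0,S_1,\dots,S_m=S$ such that:
\begin{enumerate}
\item each $S_{j+1}$ is the double of $S_j$ along a $D$-wide mirror;
\item $S$ is closed and orientable, and its non-contractible loops have length greater than $4D$;
\item in one of the $S_j$, denoted by $S_*$, all $a$-edges are interior and all $c$-edges lie on the boundary. Its dual graph is simple and $3$-regular.
\end{enumerate}
\end{prop}

\begin{proof}
The Tits representation embeds $W$ into the group of integer $6\times6$ matrices congruent to the identity modulo $2$. Reducing modulo powers of $2$, we see that $W$ is residually a finite $2$-group. Only finitely many conjugacy classes of $W$ move some point of $X$ by at most $4D$. So there is a surjection $\phi:W\to P$ onto a finite $2$-group such that every non-trivial element of $\ker\phi$ moves every point by more than $4D$.

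A \emph{marking} of a tiled surface assigns an element $\mu(\tau)\in P$ to each tile $\tau$, in such a way that $\mu(\tau')=\mu(\tau)\phi(s)$ whenever $\tau$ and $\tau'$ are glued along an edge labeled $s$. A marked surface can be developed so that the tile $\gamma\Pi$ is marked by $\phi(\gamma)$. In particular, its fundamental group lies in $\ker\phi$. To a boundary edge of $\tau$ with label $s$ we attach the involution $\mu(\tau)\phi(s)\mu(\tau)^{-1}$. It is the image under $\phi$ of the reflection in the corresponding wall, and it is constant along each side.

Fix a set $J$ of labels, and let $R$ be the set of involutions attached to sides with label in $J$. For $t\in R$ let $F$ be the union of those among these sides to which $t$ is attached. This is a $D$-wide mirror. Indeed, if two of its walls were at distance at most $2D$, the product of their reflections would be a non-trivial element of $\ker\phi$ moving a point by at most $4D$. We mark the double along $F$ by assigning $t\mu(\tau)$ to the mirror image of $\tau$. This replaces $R$ by $e_t(R)$. If $t\notin R$ we do nothing, and note that $R\subset e_t(R)$. By Lemma~\ref{lem:two-groups}, after finitely many doublings no side with label in $J$ is left.

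Starting from $\Pi$, apply this first with $J=\{a_1,a_2,a_3\}$ to get $S_*$, and then with $J=\{c_1,c_2,c_3\}$ to get $S$. Doubling preserves orientability. The assertions on loops and on the dual graph hold because the fundamental groups lie in $\ker\phi$.
\end{proof}

\section{Unfolding a thickened surface}\label{sec:unfolding}

We first fix some universal data. Let $k_0:\R\to\R$ be smooth and convex, with $k_0=0$ on $(-\infty,5]$ and $k_0(t)=t^2$ for $t\geq20$. Choose $C_0\geq3$ with $k_0''\leq C_0$, and set
\[
 \eps_0:=\frac1{10C_0},\qquad L:=\frac1{\eps_0}+3.
\]
Let $\omega:[0,\infty)\to[0,\infty)$ be smooth and concave, with $\omega(x)=x$ for $x\leq1/\eps_0$, with $\omega$ constant on $[L-1,\infty)$, and with $\omega''\geq-1$. Then
\begin{equation}\label{eq:omega}
 0\leq\omega'\leq1,\qquad \omega''\geq-\eps_0\omega,\qquad 1-\omega'^2\leq\eps_0\omega^2.
\end{equation}
The last inequality follows by multiplying the second by $2\omega'$ and integrating.

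In this section $g$ denotes an arbitrary fixed multiple of the metric of $X$, as well as the metric it induces on quotients of $X$. Widths are measured with respect to $g$. For a tiled surface $S$ we write
\[
 \Lambda(S):=\hat S\times(-\pi,\pi),\qquad K(S):=\hat S\times[-\tfrac\pi2,\tfrac\pi2],
\]
and we denote the second coordinate by $\theta$.

\begin{prop}\label{prop:unfold}
Let $S'$ be the double of $S$ along an $L$-wide mirror $F$, and let $\delta>0$. For all sufficiently small $\eta>0$ there are a uniform family of metrics $G^s$, $s\in[0,1]$, on $\Lambda(S)$, constant in $s$ near $0$ and $1$, and a bounded function $\psi\geq0$ on $\{|\theta|<\frac\pi2+\mu\}$, for some $\mu>0$, with the following properties:
\begin{enumerate}
\item $G^0=g+\eta^2d\theta^2$, the curvature of $G^s$ is at most $\frac12$, and $\partial_sG^s\geq-\delta G^s$;
\item on $\{|\theta|\geq\frac\pi2\}$ we have $G^s=g+w_s^2d\theta^2$, where the functions $w_s\geq\eta$ on $\hat S$ are non-decreasing in $s$;
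\item $\Lambda(S')$, with coordinate $\theta'$ and metric $g+\eta^2d\theta'^2$, is isometric to an open subset of $(K(S),G^1)$ whose closure lies in the interior of $K(S)$, and its subsets $\{|\theta'|\leq c\}$, $c<\pi$, are closed in $K(S)$;
\item $\psi$ is admissible for $G^1$, it equals $\eta(|\theta'|-\frac\pi2)_+$ on $\Lambda(S')$, and it is at least $\pi\eta/2$ elsewhere.
\end{enumerate}
\end{prop}

The idea is to open up $\hat S^F\times I$ like a book with spine $\hat F$, until its two covers form a single totally geodesic copy of $\hat S'$.

\begin{proof}
Let $x$ be the signed distance to $\hat F$, positive on the interior of $\hat S^F$. It is smooth on $\{x<L\}$ and convex on $\{0\leq x<L\}$. There is $x_0\in(0,1)$ such that $\{|x|\leq x_0\}$ is a flat product. On $\{x<L\}$ all our constructions are local copies of constructions along a single wall of $X$, invariant under a cocompact group of translations along that wall. On $\{x>L-1\}$ they are invariant under all local isometries of $\hat S$. This gives the uniformity of all estimates below, although $\hat S$ need not be compact. We will choose small constants $t_0\gg c\gg a\gg\eta$, in this order.

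\smallskip
\emph{Step 1: the open book.} Put $w:=\omega(x)$ on $\hat S^F$. By \eqref{eq:omega} we have $\Hess w\geq-\eps_0wg$. Let $Y$ be $\hat S^F\times\R/2\pi\Z$, with the circles over $\hat F$ collapsed to points and with the metric $g+w^2d\theta^2$. Near $\hat F$ this is the product of $\hat F$ and a flat disc. So $Y$ is a smooth manifold, of curvature at most $\eps_0$. The fixed set
\[
 \Sigma:=\hat F\cup\{\theta=\pm\tfrac\pi2\}
\]
of the reflection $\theta\mapsto\pi-\theta$ is totally geodesic and isometric to $\hat S'$. It bounds $Y^+:=\{|\theta|\leq\frac\pi2\}$. By \eqref{eq:hess} and \eqref{eq:omega}, the smooth function $u:=w\cos\theta$ satisfies
\begin{equation}\label{eq:u}
 \Hess u\geq-\eps_0u\,g_Y\qquad\text{on }Y^+.
\end{equation}

Let $t$ be the signed distance to $\Sigma$, positive inside $Y^+$. For small $t_0<x_0/4$, the collar $\{|t|\leq t_0\}$ is $\Sigma\times[-t_0,t_0]$, and its metric is even in $t$. By \cite{Wh} we can write the metric as
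\[
 dt^2+\Gamma(t^2),
\]
where $\Gamma(k)$ is a smooth family of metrics on $\Sigma$ with $\Gamma(0)=g$. Over the points of $\Sigma$ within distance $3x_0/4$ of $\hat F$, the metric $\Gamma(k)$ does not depend on $k$, and $t=x\cos\theta$. By \eqref{eq:curv} we have $\Gamma'(0)\geq-\eps_0\Gamma(0)$. The function $u$ vanishes on $\Sigma$ and has normal derivative $1$ there. Decreasing $t_0$, we may thus assume that
\begin{equation}\label{eq:collar}
 \Gamma'(k)\geq-2\eps_0\Gamma(k)\quad(0\leq k\leq t_0^2),\qquad 0.9\,t\leq u\leq1.1\,t\quad(0\leq t\leq t_0).
\end{equation}
Choose $c\in(0,t_0/2)$ such that $u\geq c$ on the part of $Y^+$ outside the collar. We will take $a\leq c/100$ and $\eta\leq a/10$.

\smallskip
\emph{Step 2: the first deformation.} Let $\omega_\eta$ be a smooth convex function on $\R$ which equals $\eta$ for $x\leq\eta/2$ and equals $x$ for $x\geq2\eta$. Define $\bar w$ on $\hat S$ as $\omega_\eta(x)$ where $x\leq1$, and as $w$ where $x\geq2\eta$. Then $\bar w\geq\eta$ and $\Hess\bar w\geq-\eps_0\bar wg$. Hence the metrics
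\[
 g+\big((1-s)\eta+s\bar w\big)^2d\theta^2,\qquad s\in[0,1],
\]
are non-decreasing in $s$ and have curvature at most $\eps_0$. The last of them agrees on $\{x>2\eta\}$ with the metric of $Y$.

\smallskip
\emph{Step 3: the second deformation.} Choose a smooth $\chi:\R\to[0,1]$ which equals $1$ on a neighborhood of $(-\infty,0]$, vanishes on $[a^2,\infty)$, and satisfies $|t\chi'|+|t^2\chi''|\leq a/10$. A slowly varying function of $\log t$ will do. Put
\[
 k(t):=t^2\chi(t)+a^2k_0(t/a),\qquad k_s(t):=(1-s)t^2+sk(t).
\]
Then $k=t^2$ outside a compact subset of $(0,20a]$, and $k=0$ on $[a^2,5a]$. On $[0,20a]$ we have $0\leq k_s=O(a^2)$, $k_s'=O(a)$ and $-a\leq k_s''\leq C_0$.

Replace the metric on the collar by $dt^2+\Gamma(k_s(t))$. This changes nothing on $\{x<x_0/2\}$ or on $\{|\theta|\geq\frac\pi2\}$. It therefore defines a deformation of the last metric of Step 2. In the modified region the shape operator is
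\[
A=\tfrac12k_s'\,\Gamma^{-1}\Gamma'=O(a).
\]
By \eqref{eq:curv} the tangential curvatures are at most $O(a)$, the mixed terms are $O(a)$, and for unit vectors $v$
\[
 K(v,\partial_t)=-\tfrac12k_s''\,\Gamma'(0)(v,v)+O(a)\leq\tfrac12C_0\eps_0+O(a).
\]
The derivative of the metric with respect to $s$ is $O(a^2)$. Concatenate the two deformations, parametrized so as to be stationary near their ends. If $a$ is small, the resulting family $G^s$ satisfies (1) and (2).

The set $\{|t-3a|<\pi\eta\}$ lies in $\{2a<t<4a\}$, and thus in $\{x>2\eta\}$, since $x\geq t$. On this set $G^1=dt^2+g$. Writing $t=3a+\eta\theta'$ we obtain (3).

\smallskip
\emph{Step 4: the function $\psi$.} Let $t_\pm:=3a\pm\pi\eta/2$, and set $\psi:=0$ on $K(S')=\{t_-\leq t\leq t_+\}$. The complement of $K(S')$ consists of an inner part, namely $Y^+\setminus\{0\leq t\leq t_+\}$, and an outer part, which contains $\{x\leq2\eta\}$ and $\{|\theta|\geq\frac\pi2\}$.

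On the inner part we use $\psi_1:=t-t_+$ and $\psi_2:=2u-c$. We define
\[
 \psi:=\begin{cases}\psi_1&\text{where }t\leq c/2,\\ \max\{\psi_1,\psi_2\}&\text{where }c/2\leq t\leq t_0,\\ \psi_2&\text{outside the collar.}\end{cases}
\]
By \eqref{eq:collar}, we have $\psi_1>\psi_2$ at $t=c/2$ and $\psi_2>\psi_1$ at $t=t_0$. So $\psi$ is continuous. Since $0\leq k'\leq C_0(t-5a)_+$ for $t\geq t_+$, we get
\[
 \Hess\psi_1=\tfrac12k'\,\Gamma'(k)\geq-\eps_0C_0(t-5a)_+G^1\geq-\psi_1G^1.
\]
Where $\psi_2$ is used, $G^1$ is the metric of $Y$. Moreover $\psi_2\geq u/3$ there: in the collar we have $\psi_2\geq\psi_1\geq t/2$, and outside it $\psi_2\geq u$. Hence \eqref{eq:u} gives $\Hess\psi_2\geq-\psi_2G^1$. Thus $\psi$ is admissible on the inner part.

On the outer part we set $\psi:=\omega(\varrho)$, with $\varrho$ defined as follows. Choose $\mu$ so small that the points with $x>x_0/4$ and $\frac\pi2\leq|\theta|<\frac\pi2+\mu$ lie in $\{-a^2\leq t\leq0\}$. On $\{x>x_0/4\}$ put $\varrho:=t_--t$. Its Hessian vanishes for $t\geq a^2$. For $|t|\leq a^2$ the Hessian is $O(a^2)$, while $\psi=\varrho\geq2a$. So $\psi$ is admissible here if $a$ is small.

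To treat $\{x<x_0/2\}$, let $X'$ be obtained from $X$ by replacing the half-plane $\{x\geq0\}$, bounded by a given wall, with a Euclidean half-plane. The function $\omega_\eta(x)$ is convex on $X'$. Therefore $X'\times\R$, with the metric $g_{X'}+\omega_\eta(x)^2d\theta^2$, is a Hadamard manifold. On $\{x<x_0/2\}$ it is a local model for $G^1$. It contains the flat half-space
\[
 H:=\{x\cos\theta\geq t_-,\ |\theta|<\tfrac\pi2\},
\]
which is convex. Let $\varrho$ be the distance to $H$. Outside $H$ this function is smooth and convex, and $|\nabla\varrho|=1$. By \eqref{eq:omega}, the function $\omega(\varrho)$ is admissible. Consider a point for which $x|\sin\theta|>2\eta$ and $x>0$, or for which $x\cos\theta>2\eta$ and $x>0$. In the Euclidean coordinates $(x\cos\theta,x\sin\theta)$, its perpendicular to $\partial H$ stays in the flat region $\{x>2\eta\}$. So $\varrho=t_--t$ at such a point. Hence the two definitions of $\varrho$ agree on their overlap, and $\psi=t_--t$ on the outer part of $\Lambda(S')$.

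Finally, $\psi$ is bounded because $\omega$ is. It is at least $\pi\eta/2$ outside $\Lambda(S')$ by construction. This proves (4).
\end{proof}

\section{Convex models of cones}\label{sec:blocks}

By a \emph{block} we mean a compact, connected, simply connected, locally convex subset of a Riemannian manifold of negative curvature, endowed with its length metric. The ambient manifold has no boundary but need not be complete.

For a large integer $n$ let $S^n$ be the closed surface given by Proposition~\ref{prop:surfaces} with $D=Ln$. We give it the metric $g_X$ induced from $X$, and we note that its injectivity radius exceeds $2n$.

\begin{prop}\label{prop:block4}
There is a four-dimensional block $N=N_{\rm in}\cup N_{\rm out}$ such that $\diam N_{\rm in}\leq1$ and
\[
 N_{\rm out}=\{(r,p,y):r_0\leq r\leq n,\ p\in S^n,\ |y|\leq y_0(r)\},
\]
where $0<r_0\leq1$ and $0<y_0\leq1$. The two closed sets $N_{\rm in}$ and $N_{\rm out}$ meet along $\{r=r_0\}$. The metric on $N_{\rm out}$ is
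\[
 dr^2+\beta(r)^2(g_X+dy^2),\qquad r/n\leq\beta(r)\leq2r/n.
\]
\end{prop}

\begin{proof}
Let $S_0,\dots,S_m=S^n$ be as in Proposition~\ref{prop:surfaces}, and put $g:=n^{-2}g_X$. All the mirrors are $L$-wide with respect to $g$. Set $\delta:=1/(10(2m+4))$. Choose $\eta\leq1/(\pi n)$ so small that Proposition~\ref{prop:unfold} applies to each of the $m$ doublings. Writing $\Lambda_j:=\Lambda(S_j)$ and $K_j:=K(S_j)$, we obtain inclusions
\[
 X\times(-\pi,\pi)=\Lambda_0\supset K_0\supset\Lambda_1\supset K_1\supset\dots\supset\Lambda_m\supset K_m,
\]
together with families $G_j^s$, functions $w_{j,s}$ and admissible functions $\psi_j$, for $j<m$. We extend the families to $s\in\R$ by letting them be constant for $s\leq0$ and for $s\geq1$. We also set $G_m^s:=g+\eta^2d\theta^2$ and $w_{m,s}:=\eta$. The coordinate $\theta$ of $\Lambda_j$ is denoted by $\theta_j$.

\smallskip
\emph{The ambient manifold.} Let $\eps>0$ be small. For $r\geq1$ put
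\[
\sigma:=\eps\log r,\qquad b(r):=re^{\delta\sigma}=r^{1+\delta\eps}.
\]
In the range $0\leq\sigma\leq2m+4$ we have $r\leq b\leq2r$, $b'\geq1$ and $b''>0$. Extend $b$ to $\R$ so that $b,b',b''>0$, and put $\sigma:=0$ for $r\leq1$. Let $\Omega\subset\R\times\Lambda_0$ be the union of the open sets
\[
 \{2j-1<\sigma<2j+2\}\times\Lambda_j,\qquad j=0,\dots,m,
\]
with the metric $dr^2+b^2G_j^{\sigma-2j}$ on the $j$-th set. These metrics agree on overlaps by Proposition~\ref{prop:unfold}(3).

By Proposition~\ref{prop:unfold}(1), the families $e^{2\delta\sigma}G_j^{\sigma-2j}$ satisfy the hypotheses of Lemma~\ref{lem:slow}. So for small $\eps$ the curvature of $\Omega$ is negative on $\{r\geq1\}$. On $\{r\leq1\}$ it is negative because $G_0^0$ has non-positive curvature and $b',b''>0$. The function $r$ is convex on $\Omega$, since the metrics on its level sets are increasing.

\smallskip
\emph{A locally convex subset.} On the $j$-th of the open sets above define
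\[
 U_j:=b\,w_{j,\sigma-2j}\,(|\theta_j|-\tfrac\pi2)_+.
\]
Where $|\theta_j|>\frac\pi2$, the metric is a negatively curved warped product with fiber $\R$ and warping function $f=b\,w_{j,\sigma-2j}$. Hence $f$ is convex, and by \eqref{eq:hess} so is $U_j$. For $j<m$ and $2j+1\leq\sigma\leq2j+2$ the metric is $dr^2+b^2G_j^1$. In this range $b\psi_j$ is convex by \eqref{eq:admissible}, and it agrees with $U_{j+1}$ on $\Lambda_{j+1}$.

Let $\rho_0:=0$, and let $\rho_j$, $j\geq1$, be the value of $b$ at $\sigma=2j-\frac12$. Define $N'\subset\Omega$ by the following conditions on a point $(r,q)$ with $2j\leq\sigma<2j+2$:
\[
 q\in\Lambda_j,\qquad U_j\leq\rho_j,\qquad\text{and}\quad b\psi_j\leq\rho_{j+1}\ \text{ if $j<m$ and }\sigma\geq2j+1.
\]
The second condition gives $|\theta_j|\leq\frac\pi2+\eta^{-1}e^{-1/(2\eps)}$. So, for small $\eps$, the point $q$ is as close to $K_j$ as we wish, and $\psi_j(q)$ is defined.

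Let us check the values of $\sigma$ at which the conditions change. For $\sigma\leq2j+\frac54$ we have $b/\rho_{j+1}\leq e^{-1/(4\eps)}$. As $\psi_j$ is bounded, the third condition then holds automatically. For $\sigma\geq2j+\frac74$ the third condition forces $\psi_j\leq e^{-1/(4\eps)}$, and hence $q\in\Lambda_{j+1}$. There $U_j=0$ and $b\psi_j=U_{j+1}$, so all the conditions reduce to $U_{j+1}\leq\rho_{j+1}$. Thus $N'$ is locally an intersection of sublevel sets of convex functions, and it is locally convex.

Let $r_*$ and $R$ be the values of $r$ at $\sigma=2m$ and $\sigma=2m+1$, and put $N'':=N'\cap\{r\leq R\}$. This is a closed subset of $\R\times K_0$. Its metric dominates $dr^2+b^2G_0^0$ up to a constant factor, so it is a proper length space. The functions $U_j$ and $b\psi_j$ are non-decreasing in $r$, and $\Lambda_{j+1}\subset K_j$. Therefore $(r,q)\in N''$ implies $(r',q)\in N''$ for all $r'\leq r$. It follows that $N''$ deformation retracts to the contractible set $(-\infty,1]\times K_0$. Hence $N''$ is a proper ${\rm CAT}(0)$-space.

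\smallskip
\emph{Truncation.} Let $Z:=N''\cap\{r=r_*\}$. Every point of $Z$ is joined by a radial segment to $\{1\}\times\overline{\Lambda_m}$. This set is compact and does not depend on $\eps$. So $\diam Z\leq2r_*+C$, with $C$ independent of $\eps$. Let $B\subset N''$ be the closed ball of radius $2r_*+C+1$ about a point of $Z$, and put
\[
 N_{\rm in}:=B\cap\{r\leq r_*\},\qquad N_{\rm out}:=N''\cap\{r\geq r_*\}.
\]
Their union $N$ is compact and connected. It agrees locally with $N''$ at points with $r\geq r_*$, and with $B$ at the other points. So $N$ is convex in $N''$, and it is a block. Since $R/r_*=e^{1/\eps}$, for small $\eps$ both $r_*$ and $\diam N_{\rm in}$ are at most $R/n$. It remains to multiply all lengths by $n/R$ and to put $y:=n\eta\theta_m$ and $\beta:=b/R$.
\end{proof}

With one more normal direction we can twist the last product and then expand its fibers.

\begin{prop}\label{prop:block5}
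Let $\zeta\in H^1(S^n;\Z)$, and let $\tilde S\to S^n$ be the double cover defined by $\zeta$ modulo $2$, with deck involution $\tau$. There are a five-dimensional block $N$ and a map $\iota:\tilde S\to N$ which multiplies lengths of curves by at most $2$ and satisfies $d(\iota(p),\iota(\tau p))\geq n$ for all $p\in\tilde S$.
\end{prop}

\begin{proof}
Let $\xi$ be a smooth closed $1$-form on $S^n$ representing $\pi\zeta$. Repeat the construction of $\Omega$ and $N'$ up to $\sigma=2m+1$, taking $\eta$ small also in terms of $\xi$, with every $\Lambda_j$ replaced by its Riemannian product with $\R$. Denote the new coordinate by $y_2$ and add the condition $|y_2|\leq2\eta$. This condition is convex by \eqref{eq:admissible} and \eqref{eq:hess}, applied to $b\,(|y_2|-2\eta)_+$; here \eqref{eq:hess} is used with fiber the $y_2$-line. The previous arguments apply without change.

For $2m\leq\sigma\leq2m+1$ the metric is $dr^2+b^2(g+|dy|^2)$, where $y:=\eta\theta_m+iy_2\in\mathbb C$. In this range we further require that $b(|y|-\eta)_+\leq\rho$, where $\rho$ is the value of $b$ at $\sigma=2m+\frac12$. As before, this convex condition is automatic near $\sigma=2m$. Near $\sigma=2m+1$ it forces $|y|<\frac32\eta$ and implies all the other conditions.

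For $2m+1\leq\sigma\leq2m+4$ we continue $\Omega$ with the cross-section $S^n\times\{|y|<\frac32\eta\}$ and the metric
\[
 dr^2+b^2G_\sigma,\qquad G_\sigma:=g+\ell(\sigma)^2\,|dy+is(\sigma)y\,\xi|^2.
\]
Here $s$ increases from $0$ to $1$ inside the interval $(2m+1,2m+2)$, and $\ell$ increases from $1$ to $1/\eta$ inside $(2m+2,2m+3)$. Both functions are constant elsewhere. Since $\xi$ is closed, $G_\sigma$ is locally a product of $g$ and a flat metric. Moreover $\partial_\sigma G_\sigma\geq-C\eta\sup|\xi|\,G_\sigma\geq-\delta G_\sigma$. So Lemma~\ref{lem:slow} again gives negative curvature for small $\eps$.

We continue $N'$ by the condition $U\leq\rho$, where $U:=b\ell\,(|y|-\eta)_+$. To see that $U$ is convex, write $y=\nu e^{i\vartheta}$ and $f:=b\ell$. The metric is
\[
 dr^2+f^2d\nu^2+h_{r,\nu},\qquad h_{r,\nu}:=b^2g+f^2\nu^2(d\vartheta+s\xi)^2.
\]
The $(r,\nu)$-surfaces are totally geodesic, hence negatively curved. So $f$ is convex, and $U$ is convex along these surfaces by \eqref{eq:hess}. Where $U>0$, its Hessian has no mixed terms, and in the remaining directions it equals
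\[
 \tfrac12\left(\partial_rU\,\partial_rh+f^{-2}\partial_\nu U\,\partial_\nu h\right).
\]
All four derivatives in this expression are non-negative. Thus $U$ is convex.

Let $R$ now be the value of $r$ at $\sigma=2m+\frac72$. As before, $N'\cap\{r\leq R\}$ is a proper ${\rm CAT}(0)$-space. Let $N$ be a closed ball in it which contains the compact set $N'\cap\{r=R\}$. For $r\geq R/2$ we have $s=1$ and $\ell=1/\eta$, provided $\eps$ is small. The connection $d+i\xi$ is flat, with holonomy $(-1)^\zeta$. Parallel transport of a vector of norm $\eta$ and of its negative therefore defines a horizontal immersion $\iota:\tilde S\to\{r=R\}$, for which $\tau$ corresponds to $y\mapsto-y$. It multiplies $g$-lengths by $b(R)\leq2R$.

Consider a curve from $\iota(p)$ to $\iota(\tau p)$. If it reaches $\{r\leq R/2\}$, its length is at least $R$. Otherwise its length is at least $R/2$ times the $G_{2m+3}$-length of its projection to the cross-section. The latter length is at least $2$. Indeed, the further projection to $S^n$ is a loop. If this loop is not contractible, it has $g$-length greater than $4L$. If it is contractible, the curve lifts to the Riemannian product $X\times\mathbb C$, where it joins two points of one fiber at distance $2\ell\eta=2$. So $d(\iota(p),\iota(\tau p))\geq R$. Multiplying all lengths by $n/R$ completes the proof.
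\end{proof}

\section{Extending blocks to Hadamard manifolds}

\begin{lem}\label{lem:extend}
Every block $N$ is isometric to a convex subset of a Hadamard manifold $M_N$ of the same dimension, with the following properties. The curvature is negative everywhere and is at most $-1$ outside the $1$-neighborhood of $N$. Outside a compact set the metric has the form $dt^2+e^{4t}g_\infty$, where $g_\infty$ is a metric on a closed manifold and is flat on some open set.
\end{lem}

\begin{proof}
Near $N$, the distance $d_N$ to $N$ is locally the distance to a convex subset of a small ${\rm CAT}(0)$ ball, so it is convex. For small $t$ the neighborhood $\{d_N\leq t\}$ is thus compact and locally convex, and it deformation retracts to $N$. Hence it is ${\rm CAT}(0)$. Adding to $d_N$ a small multiple of the squared distance to a point of $N$, we get a strictly convex function. By \cite{GW}, such a function can be uniformly approximated by smooth functions with positive definite Hessian. A suitable sublevel set $N_1\supset N$ of an approximating function is a compact contractible manifold with smooth, strictly convex boundary, and it lies in the $\frac12$-neighborhood of $N$.

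On an exterior collar $[0,t_0]\times\partial N_1$, with $t_0<\frac12$, the metric is $dt^2+g_t$, and its shape operator satisfies $A\geq c>0$. Consider the metric $dt^2+h(t)^2g_t$, where $h(0)=1$ and $z:=h'/h$ is non-negative and non-decreasing. Its shape operator is $A+z$. Compare \eqref{eq:curv} for the two metrics, on planes which correspond under rescaling of the tangential directions. The radial curvature decreases by at least $z'+z^2+2cz$. The tangential curvature decreases by at least $z^2+2cz$, up to an error $O(1-h^{-1})$. The mixed term changes by $O(1-h^{-1})$. Since $1-h^{-1}\leq\log h\leq t_0z$, these errors are absorbed by $2cz$ if $t_0$ is small, independently of $h$. All curvatures are then less than $-z^2$.

Leave $g_t$ unchanged for $t\leq t_0/2$, and continue it to a smooth family on $[0,\infty)$ which for $t\geq t_0$ equals a fixed metric $g_\infty$ having a flat open subset. Let $z$ vanish near $0$ and equal a large constant $\kappa$ for $t\geq t_0/3$. By \eqref{eq:curv}, the curvature on $\{t\geq t_0/3\}$ is $-\kappa^2+O(\kappa)$, which is at most $-1$ for large $\kappa$. For $t\geq t_0$ the mixed terms vanish, and the radial and tangential curvatures are
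\begin{equation}\label{eq:end}
 -(z'+z^2)\qquad\text{and}\qquad h^{-2}K_{g_\infty}-z^2.
\end{equation}
Once $h$ is large we let $z$ decrease slowly from $\kappa$ to $2$, keeping these curvatures at most $-1$. After multiplying $g_\infty$ by a constant we have the required end. The resulting manifold is complete and simply connected. The subset $N$ is connected and locally convex, hence convex.
\end{proof}

\begin{prop}\label{prop:chain}
Let $N_1,N_2,\dots$ be blocks of the same dimension $d$.
\begin{enumerate}
\item There is a negatively curved Hadamard $d$-manifold $M$ which contains the $N_k$ as convex subsets and has curvature at most $-1$ outside their $1$-neighborhoods. Moreover, for some $o\in M$, the distances $D_k:=d(o,N_k)$ satisfy $D_k\geq\diam N_k$ and $D_{k+1}\geq10D_k$.
\item There is a Hadamard $d$-manifold with curvature in $[-5,0)$ which contains, for every $k$, a convex copy of $N_k$ scaled by some factor $\lambda_k\geq1$.
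\end{enumerate}
\end{prop}

\begin{proof}
Over the flat open set, the end of $M_{N_k}$ has constant curvature $-4$. In the upper half-space model it contains the region under a horosphere and over a Euclidean ball. It therefore contains two hyperbolic half-spaces $H_k^-$ and $H_k^+$, with hyperbolic neighborhoods, which are as far from $N_k$ and from each other as we wish. Remove their interiors, and glue $\partial H_k^+$ to $\partial H_{k+1}^-$ by an isometry. We keep $H_1^-$ and choose $o$ in it. The result is smooth, complete and simply connected. Since $D_k\geq d(\partial H_k^-,N_k)$, the conditions in (1) can be arranged inductively.

For (2), the curvature of $M_{N_k}$ is bounded, so we can first scale this manifold by some $\lambda_k\geq1$ to make its curvature at least $-1$. On its end we then have $z=2/\lambda_k$. Far out, let $z$ increase to $2$, with $0\leq z'\leq1$. By \eqref{eq:end} the curvature stays in $[-5,0)$. Now glue as before.
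\end{proof}

\section{Proofs of the main results}

Let $N^n$ be the block of Proposition~\ref{prop:block4}, and define $\iota_n:S^n\to N^n$ by $\iota_n(p):=(n,p,0)$. A curve between two points of $\iota_n(S^n)$ either reaches $\{r\leq n/2\}$ or stays in the region where $\beta\geq\frac12$. Hence
\begin{equation}\label{eq:iota}
 \tfrac12\min\{d(p,p'),n\}\leq d(\iota_n(p),\iota_n(p'))\leq2d(p,p').
\end{equation}

\begin{lem}\label{lem:cover}
Suppose that $\rho^2>4(d+1)/\lambda_0$ and $n>2(D+2\rho)$. Then $N^n$ has no covering by sets of diameter at most $D$ such that every ball of radius $2\rho$ meets at most $d+1$ of them.
\end{lem}

\begin{proof}
Suppose that $(V_i)$ is such a covering. It is finite, by compactness. The functions $u_i:=(\rho-d(\iota_n(\cdot),V_i))_+$ on $S^n$ are $2$-Lipschitz. At each point at most $d+1$ of them are non-zero, and one of them equals $\rho$. So the functions $\varphi_i:=u_i/(\sum_ju_j^2)^{1/2}$ satisfy
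\[
 \sum_i\varphi_i^2=1,\qquad\sum_i|\nabla\varphi_i|^2\leq\frac{4(d+1)}{\rho^2}<\lambda_0
\]
almost everywhere. It follows that $\int|\nabla\varphi_i|^2<\lambda_0\int\varphi_i^2$ for some $i$. By \eqref{eq:iota}, the support of $\varphi_i$ has diameter less than $n$. It thus lifts to $X$, contradicting \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be obtained from the blocks $N^n$, for all large $n$, by Proposition~\ref{prop:chain}(1). Assertion (2) follows from Lemma~\ref{lem:cover}.

To prove (3), let $T_n$ be the push-forward under $\iota_n$ of the fundamental cycle $[S^n]$. Then $\mass{T_n}\leq4\area(S^n)$. Let $V$ be a filling of $T_n$. Since the nearest point projection onto $N^n$ is $1$-Lipschitz, we may assume that $V$ is supported in $N^n$. Extend $r$ to a $1$-Lipschitz function on $N^n$ by the constant $r_0$ on $N_{\rm in}$. The projection $P:\{r>n/2\}\to S^n$ is locally $2$-Lipschitz. For almost every $s\in(n/2,n)$, the restriction of $V$ to $\{r>s\}$ has boundary $T_n-V_s$, where $V_s$ is the suitably oriented slice of $V$. Every $3$-current in a surface vanishes, so $P_\#V_s=P_\#T_n=[S^n]$. Hence $\mass{V_s}\geq\frac14\area(S^n)$. The slicing inequality now gives
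\[
 \mass{V}\geq\frac n8\area(S^n)\geq\frac n{32}\mass{T_n}.
\]

It remains to prove (1). Let $\gamma$ be a geodesic segment of length $n$ in $S^n$. The argument for \eqref{eq:iota} shows that $[n/2,n]\times\gamma\times\{0\}\subset N^n$ is biLipschitz to a Euclidean square of side $n$, with a constant independent of $n$. So $\asrk(M)\geq2$.

Suppose that $\asrk(M)\geq3$. Then some asymptotic cone of $M$, with scaling factors $1/s_i\to0$, contains a topological $3$-ball $B$. A point of the cone which is not a limit of points of $\bigcup_nN^n$ has a neighborhood which is a limit of convex balls of curvature at most $-1$. Such a neighborhood is a real tree. Thus $B$ lies in the limit of $\bigcup_nN^n$.

Each block lies in an annulus $\{D_k\leq d(o,\cdot)\leq2D_k\}$, and $D_{k+1}\geq10D_k$. Replacing $B$ by a small ball around a point other than the limit of $o$, we may therefore assume that $B$ lies in the limit of a single sequence $N^{n_i}$. The inner parts of these blocks converge to at most one point. Choose a different point of $B$, and represent it by points $(r_i,p_i,y_i)$. The limit of $r_i/s_i$ is then positive, possibly infinite.

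The ball of radius $r_i/10$ about $(r_i,p_i,y_i)$ in $N^{n_i}$ is convex. It projects into the ball of radius $n_i/9$ about $p_i$ in $S^{n_i}$, which lifts isometrically to $X$. Forgetting the coordinate $y$, we obtain a quasi-isometric embedding of the former ball into
\[
\R\times\frac{r_i}{n_i}X,
\]
with constants independent of $i$. As $X$ is Gromov hyperbolic and $r_i/n_i\leq1$, a smaller ball in $B$ admits a biLipschitz embedding into the product of $\R$ and a real tree. This is impossible, because compact subsets of such a product have topological dimension at most two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:products}]
Let $M$ be as in Theorem~\ref{thm:main} and let $k\geq3$. Clearly $M\times\R^{k-2}$ has asymptotic rank at least $k$. Suppose that one of its asymptotic cones $C\times\R^{k-2}$ contains a normed $(k+1)$-ball. The projection to $\R^{k-2}$ is affine along geodesics, and hence on this ball. Its fiber through the center contains a $3$-ball lying in a copy of the asymptotic cone $C$ of $M$. We have just seen that there is no such ball.

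Let $V_n$ be a filling of $T_n$, let $Q:=[0,l]^{k-2}$, and put $Z:=\partial(V_n\times[Q])$. As $l\to\infty$ we have $\mass{Z}=(\mass{T_n}+o(1))\,l^{k-2}$. Slicing a filling of $Z$ by the projection to $\R^{k-2}$ gives a filling of $\pm T_n$ over almost every point of $Q$. So $\fillvol(Z)\geq\fillvol(T_n)\,l^{k-2}$, and \eqref{eq:linear} fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Apply Proposition~\ref{prop:chain}(2) to the blocks $N^n$. Suppose that the resulting manifold has asymptotic Nagata dimension at most $d$, with constant $c$. Fix a large $\rho$. Restrict a covering at scale $\lambda_n\rho$ to the copy of $\lambda_nN^n$, and scale back. For large $n$ this gives a covering of $N^n$ which is excluded by Lemma~\ref{lem:cover} with $D=c\rho$. A final rescaling brings the curvature into $[-1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
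We use the following theorem of Marcus, Spielman and Srivastava \cite{MSS}. The edges of every finite simple $3$-regular graph admit signs $s(uv)=\pm1$ such that all eigenvalues of the signed adjacency matrix are at most $2\sqrt2$. Apply it to the dual graph $\mathcal G$ of the surface $S_*\subset S^n$ from Proposition~\ref{prop:surfaces}(3). For every map $\Phi$ from the vertices of $\mathcal G$ to a Hilbert space we obtain
\begin{equation}\label{eq:poincare}
 (3-2\sqrt2)\sum_v\|\Phi(v)\|^2\leq\sum_{uv}\|\Phi(u)-s(uv)\Phi(v)\|^2,
\end{equation}
where the second sum runs over the edges.

Realize $\mathcal G$ in $S_*$, with edges of length at most a constant $l$ depending only on $\Pi$. It is a retract of $S_*$, and hence of $S^n$. The signs define a class in $H^1(\mathcal G;\Z/2)$, which lifts to an integral class since $\mathcal G$ is a graph. Let $\zeta\in H^1(S^n;\Z)$ be the pull-back of this lift. Let $\iota:\tilde S\to N_n$ be given by Proposition~\ref{prop:block5}, and let $M$ be a Hadamard $5$-manifold containing all the $N_n$ as convex subsets.

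Suppose that $f$ is a coarse embedding of $M$ into a Hilbert space, with control functions $\rho_\pm$. The two lifts $v^+,v^-\in\tilde S$ of each vertex $v$ can be named in such a way that an edge $uv$ lifts to edges joining $u^\pm$ to $v^\pm$ if $s(uv)=1$, and $u^\pm$ to $v^\mp$ otherwise. Put
\[
 \Phi(v):=f(\iota(v^+))-f(\iota(v^-)).
\]
Then $\|\Phi(v)\|\geq\rho_-(n)$ for every vertex, and $\|\Phi(u)-s(uv)\Phi(v)\|\leq2\rho_+(2l)$ for every edge. There are $\frac32$ times as many edges as vertices, so \eqref{eq:poincare} yields
\[
 (3-2\sqrt2)\,\rho_-(n)^2\leq6\,\rho_+(2l)^2.
\]
This is a contradiction for large $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} L.~Ambrosio, B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000), 1--80.
\bibitem{AT} G.~Arzhantseva, R.~Tessera, \emph{Relative expanders}, Geom. Funct. Anal. 25 (2015), 317--341.
\bibitem{BaH} C.~B\"ar, B.~Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022).
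\bibitem{BO} R.~L.~Bishop, B.~O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc. 145 (1969), 1--49.
\bibitem{BH} M.~R.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{DLPS} C.~Dru\c{t}u, U.~Lang, P.~Papasoglu, S.~Stadler, \emph{Minimal tetrahedra and an isoperimetric gap theorem in non-positive curvature}, arXiv:2502.03389.
\bibitem{FJ} F.~T.~Farrell, L.~E.~Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989), 899--908.
\bibitem{GW} R.~E.~Greene, H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 47--84.
\bibitem{Gr} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.
\bibitem{IN} H.~Izeki, S.~Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005), 147--188.
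\bibitem{JL} M.~J{\o}rgensen, U.~Lang, \emph{Geodesic spaces of low Nagata dimension}, Ann. Fenn. Math. 47 (2022), 83--88.
\bibitem{Ko} T.~Kondo, \emph{${\rm CAT}(0)$ spaces and expanders}, Math. Z. 271 (2012), 343--355.
\bibitem{LS} U.~Lang, T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. 2005, 3625--3655.
\bibitem{LSU} U.~Lang, S.~Stadler, D.~Urech, \emph{Isoperimetric inequalities in Hadamard spaces of asymptotic rank two}, arXiv:2506.04882.
\bibitem{MSS} A.~Marcus, D.~Spielman, N.~Srivastava, \emph{Interlacing families I: Bipartite Ramanujan graphs of all degrees}, Ann. of Math. 182 (2015), 307--325.
\bibitem{PS} P.~Papasoglu, E.~Swenson, \emph{Asymptotic dimension of 3-dimensional ${\rm CAT}(0)$ manifolds}, arXiv:2609.01819.
\bibitem{Pe} J.~W.~Peteranderl, \emph{Linear isoperimetric filling inequalities in Hadamard spaces at and above the asymptotic rank}, arXiv:2608.26059.
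\bibitem{PV} S.~Pigola, G.~Veronelli, \emph{The smooth Riemannian extension problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).
\bibitem{St} S.~Stadler, \emph{${\rm CAT}(0)$ spaces without linear filling at the asymptotic rank}, arXiv:2609.33633.
\bibitem{We} S.~Wenger, \emph{The asymptotic rank of metric spaces}, Comment. Math. Helv. 86 (2011), 247--275.
\bibitem{Wh} H.~Whitney, \emph{Differentiable even functions}, Duke Math. J. 10 (1943), 159--160.
\bibitem{Wi} R.~Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. 3 (2011), 377--384.
\bibitem{Yu} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.
\end{thebibliography}

\end{document}
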